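\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\J{{\mathcal J}}
\def\kb{{\bar k}}
\def\Zl{{\Z_\ell}}
\def\Ql{{\Q_\ell}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{Ceresa's theorem over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


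\begin{abstract}
Let $g\geq 3$. For all but a fraction $O(1/\log q)$ of the curves $C$ of
genus $g$ over $\F_q$, the cycles $W_d$ and $W_d^-$ on the jacobian of $C$,
$1\leq d\leq g-2$, are not algebraically equivalent over the algebraic
closure of $\F_q$. The estimate is uniform in the characteristic. The
difference $W_d-W_d^-$ has finite order, and in codimension two the number
of prime factors of its order in the Griffiths group obeys the
Erd\H{o}s--Kac law. For all but finitely many pairs $(g,q)$, some curve of
genus $g$ over $\F_q$ has an algebraically nontrivial Ceresa cycle.
\end{abstract}

\maketitle

%===================================================================
\section{Statement of Results}
%===================================================================
Let $k=\F_q$ be a finite field of characteristic $p$, with algebraic closure
$\kb$ and Frobenius automorphism $F:t\mapsto t^q$. Let $C$ be a smooth
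projective geometrically connected curve of genus $g\geq 3$ over $k$, and
let $J$ be its jacobian. A point $x$ of $C$ determines an embedding
$C\hookrightarrow J$. We write $W_d\subset J$ for the sum of $d$ copies of
the image, and $W_d^-$ for the transform of $W_d$ by $-1$. The
{\em Ceresa cycles}
$$
Z_d=W_d-W_d^-,\qquad 1\leq d\leq g-2,
$$
are homologically trivial. Up to algebraic equivalence they do not depend
on $x$. Denote by $n_d(C)$ the order of $Z_d$ in the Griffiths group of
$J_\kb$, that is, modulo algebraic equivalence over $\kb$.

In \cite{Cer} G.~Ceresa proves that on the jacobian of a very general
complex curve no $Z_d$ is algebraically trivial. In \cite{Fak} N.~Fakhruddin
extends Ceresa's theorem to the generic curve in positive characteristic.
Examples over number fields go back to B.~Harris and S.~Bloch
\cite{Har,Blo}. None of this decides what happens over $\kb$. The curves for
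which $Z_d$ is algebraically trivial form a countable union of subvarieties
of the moduli space, and such a union can miss the generic point and still
contain every $\kb$-point. The locus where $Z_d$ is torsion does exactly
that: by a theorem of C.~Soul\'e \cite{Sou}, homologically trivial
$1$-cycles on abelian varieties over finite fields are torsion in the Chow
group, and the same follows for all $Z_d$ (see \eqref{pontr}). So all the
numbers $n_d(C)$ are finite, and no argument with rational coefficients can
show that they exceed $1$.

Torsion Abel--Jacobi classes over finite fields have been computed for the
reductions of some special curves of genus $3$ (see \cite{Blo,BST}). In
\cite{Sch1,Sch2} C.~Schoen uses such classes to show that Griffiths groups
over $\kb$ can be nonzero, and studies the image of the Abel--Jacobi map.
The closest result to ours is in \cite{ELS}. There J.~Ellenberg, A.~Logan and
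P.~Srinivasan fix a prime $\ell>3$ and a curve over a number field with open
$\ell$-adic Galois image and non-torsion $\ell$-adic Ceresa class. They show
by Chebotarev's theorem that the orders of the classes of its reductions are
divisible by arbitrarily high powers of $\ell$. Their invariant is a point of
the jacobian, and it obstructs rational equivalence only. To our knowledge it
was not known whether, for each $p$ and $g$, even one curve has $n_1(C)>1$.

We show that Ceresa's theorem holds over $\kb$, with ``almost all'' in place
of ``very general''. Probabilities refer to the finite set of isomorphism
classes of curves of genus $g$ over $k$, the curve $C$ having weight
$1/\#\Aut_k(C)$. Constants implied by $O$ and $\ll$ depend only on $g$.

\begin{thm}[The Main Theorem]\label{mainthm}
Let $g\geq 3$, let $q$ be a power of a prime $p$, and let $z\geq 2$ be a real
number. With probability
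$$
1-O\left(\frac{\log z}{\log q}\right),
$$
a curve $C$ of genus $g$ over $\F_q$ has the following property: some prime
$\ell>z$, different from $p$, divides all of the integers
$n_1(C),\dots,n_{g-2}(C)$.

In particular, with probability $1-O(1/\log q)$ none of the cycles
$Z_1,\dots,Z_{g-2}$ is algebraically equivalent to zero over $\overline\F_q$.
\end{thm}

For the cycle $Z_{g-2}$, which has codimension two and equals $C-C^-$ when
$g=3$, we also bound the order from above and obtain a limit law. Let
$\omega(n)$ be the number of distinct prime factors of $n$. Throughout,
$\ell_0>g$ is a sufficiently large constant depending only on $g$.

\begin{thm}\label{ekthm}
Fix $g\geq 3$ and let $q\to\infty$ through arbitrary prime powers.
\begin{itemize}
\item[(a)] For a fixed prime $\ell\geq\ell_0$ not dividing $q$, the
probability that $\ell$ divides $n_{g-2}(C)$ is
$\ell^{-1}+O(\ell^{-3/2})+o(1)$.
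\item[(b)] The distribution of
$$
\frac{\omega(n_{g-2}(C))-\log\log q}{\sqrt{\log\log q}}
$$
converges to the standard normal distribution.
\end{itemize}
\end{thm}

Small fields are covered by the next statement.

\begin{thm}\label{smallthm}
Let $z\geq 2$. For all but finitely many pairs $(g,q)$ with $g\geq 3$, there
is a curve $C$ of genus $g$ over $\F_q$ such that $n_1(C)$ has a prime factor
greater than $z$.
\end{thm}

We deduce Theorem \ref{mainthm} in Section \ref{mainpf} from the two results
stated below and an equidistribution theorem, which is proved in Section
\ref{equi}. Theorem \ref{ekthm} is proved in Section \ref{eksect}, and the
curves of Theorem \ref{smallthm} are constructed in Section \ref{examples}.

\begin{rmk}
By Theorem \ref{ekthm}(a), a single large prime $\ell$ detects the cycle on
only about one curve in $\ell$. We reach almost all curves because different
primes behave independently and $\sum 1/\ell$ diverges. The rate $1/\log q$
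comes from this sum, and we do not expect it to be optimal. We prove nothing
about the power of $p$ in $n_d(C)$.
\end{rmk}

Let $P_C(T)\in\Z[T]$ be the characteristic polynomial of Frobenius on $J$.
Index its roots as $\alpha_{\pm1},\dots,\alpha_{\pm g}$, with
$\alpha_i\alpha_{-i}=q$. If they are distinct, then $\Gal(P_C/\Q)$ is a
subgroup of the group $\B_g$ of permutations of $\{\pm1,\dots,\pm g\}$ that
commute with $i\mapsto-i$. A set $\{a,b,c\}$ of indices is called an
{\em admissible triple} if $|a|$, $|b|$, $|c|$ are distinct.

\begin{defn}
The curve $C$ is {\em typical} if $P_C$ has distinct roots,
$\Gal(P_C/\Q)=\B_g$, and $J$ has $p$-rank at least $2$.
\end{defn}

If $x\in C(k)$ and $\ell\neq p$, the cycle $Z_1$ has an Abel--Jacobi class
modulo $\ell$,
$$
\nu_\ell(C,x)\in H^1\bigl(k,(\Lambda^3J[\ell])(-1)\bigr),
$$
whose definition is recalled in Section \ref{equi}. The following auxiliary
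theorem, proved in Section \ref{auxpf}, turns information about the Galois
action modulo $\ell$ into information about algebraic equivalence over $\kb$.

\begin{thm}\label{auxthm}
Let $C$ be a typical curve over $k$, let $x\in C(k)$, and let
$\ell\geq\ell_0$ be a prime different from $p$. Assume that
\begin{itemize}
\item[(a)] $F$ fixes no nonzero point of $J[\ell]$,
\item[(b)] $\nu_\ell(C,x)\neq0$.
\end{itemize}
Then $\ell$ divides $n_d(C)$ for $1\leq d\leq g-2$.
\end{thm}

Its first hypothesis rarely fails, as we show in Section \ref{typsect}.

\begin{thm}\label{typthm}
There is $\epsilon=\epsilon(g)>0$ such that a curve of genus $g$ over $\F_q$
is typical with probability $1-O(q^{-\epsilon})$.
\end{thm}

\begin{rmk}
The maximality of $\Gal(P_C/\Q)$ for most members of a family with large
monodromy is due to N.~Chavdarov \cite{Cha}. E.~Kowalski \cite{Kow} made it
quantitative by sieving Frobenius classes modulo many primes at once. We use
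their method, with the symplectic group replaced by an affine group that also
records the class $\nu_\ell$.
\end{rmk}

%===================================================================
\section{Proof of the Main Result}\label{mainpf}
%===================================================================
In Theorems \ref{mainthm}, \ref{ekthm} and \ref{typthm} we may assume that
$q$ is large in terms of $g$. It is convenient to count pointed curves
$(C,x)$ over $k$, with weight $1/\#\Aut_k(C,x)$. The total weight lying over
$C$ is $\#C(k)/\#\Aut_k(C)$, and $\#C(k)=q+O(q^{1/2})$. So passing to pointed
curves changes the probability of any property of $C$ by $O(q^{-1/2})$. From
now on $\Pr$ denotes probability on the set of pointed curves.

Let $m$ be odd and square-free. Put $V_m=\Lambda^3(\Z/m)^{2g}$, and let an
element $s$ of $\GSp_{2g}(\Z/m)$ with multiplier $\mu(s)$ act on $V_m$ by
$\mu(s)^{-1}\Lambda^3s$. Put
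$$
\Gamma_m=V_m\rtimes\GSp_{2g}(\Z/m),\qquad
\Gamma_m(\gamma)=\{(v,s)\in\Gamma_m\mid\mu(s)=\gamma\}.
$$
Then $\Gamma_m(\gamma)=\prod_{\ell\mid m}\Gamma_\ell(\gamma)$, and
$\#\Gamma_m\leq m^A$ with $A=\binom{2g}{3}+4g^2$. The {\em density} of a
subset $E$ of $\Gamma_m(\gamma)$ is $\delta(E)=\#E/\#\Gamma_m(\gamma)$. We
call $E$ {\em invariant} if it is stable under conjugation by $\Gamma_m$.

If $p\nmid m$, a pointed curve determines a conjugacy class
$\Fr_m=\Fr_m(C,x)$ contained in $\Gamma_m(q)$. Its component at $\ell$ is the
class of $(v,s)$, where $s$ is the matrix of $F$ on $J[\ell]$ and $v$
represents $\nu_\ell(C,x)\in V_\ell/(s-1)V_\ell$. Section \ref{equi} is
devoted to the following estimate.

\begin{thm}\label{chebthm}
Let $m$ be odd, square-free and prime to $p$. For every invariant subset
$E$ of $\Gamma_m(q)$,
$$
\Pr(\Fr_m\subset E)=\delta(E)+O(m^Aq^{-1/2}).
$$
\end{thm}

To compute densities we pass to characteristic polynomials. Let
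$\ell\geq\ell_0$, $\ell\neq p$. The polynomials
$$
P(T)=\prod_{i=1}^g(T-t_i)(T-t_{-i})=T^{2g}+a_1T^{2g-1}+a_2T^{2g-2}+\cdots,
\qquad t_it_{-i}=q,
$$
form an affine space $\A^g$ over $\F_\ell$ with coordinates $a_1,\dots,a_g$.
The map $(t_1,\dots,t_g)\mapsto P$ identifies $\A^g$ with the quotient of the
torus $\G_{\rm m}^g$ by $\B_g$. Each $P\in\A^g(\F_\ell)$ is the
characteristic polynomial of $\ell^{2g^2}(1+O(1/\ell))$ elements of
$\GSp_{2g}(\F_\ell)$ with multiplier $q$ (see \cite[\S3]{Cha}). Therefore,
for every $R\subset\A^g(\F_\ell)$,
\begin{equation}\label{polys}
\delta\{(v,s)\in\Gamma_\ell(q)\mid\det(T-s)\in R\}
=\frac{\#R}{\ell^g}\,\bigl(1+O(1/\ell)\bigr).
\end{equation}
The product over all admissible triples
\begin{equation}\label{defD}
D(P)=\prod_{\{a,b,c\}}(q-t_at_bt_c)
\end{equation}
is $\B_g$-invariant. So it is a polynomial in $a_1,\dots,a_g$ and
$q^{\pm1}$, with integer coefficients depending only on $g$. Define two
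invariant subsets of $\Gamma_\ell(q)$ by
\begin{align*}
E_\ell&=\{(v,s)\mid\det(1-s)\neq0,\ v\notin(s-1)V_\ell\},\\
E'_\ell&=\{(v,s)\mid D(\det(T-s))=0\},
\end{align*}
the determinants being taken on $\F_\ell^{2g}$. The inclusion
$\Fr_\ell\subset E_\ell$ says precisely that conditions (a) and (b) of
Theorem \ref{auxthm} hold.

\begin{lemma}\label{denslem}
We have $E_\ell\subset E'_\ell$, and both sets have density
$\ell^{-1}+O(\ell^{-3/2})$.
\end{lemma}

\begin{proof}
Let $Y\subset\A^g$ be the zero locus of $D$, with its reduced structure. The
group $\B_g$ is transitive on admissible triples, so $Y$ is the image of
$\{t_1t_2t_3=q\}\cong\G_{\rm m}^{g-1}$. Hence $Y$ is a geometrically
irreducible hypersurface of bounded degree, and by \cite{LW}
$$
\#Y(\F_\ell)=\ell^{g-1}+O(\ell^{g-3/2}).
$$
Over $\overline\F_\ell$ we can solve $t_1t_2t_3=q$ with no $t_{\pm i}$ equal
to $1$. So $Y$ is not contained in the hyperplane $P(1)=0$, and only
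$O(\ell^{g-2})$ of its rational points lie there.

If $s$ has eigenvalues $t_{\pm i}$, then its eigenvalues on $V_\ell$ are the
numbers $t_at_bt_c/q$ for admissible triples and the numbers
$t_at_{-a}t_c/q=t_c$. Thus, when $\det(1-s)\neq0$, we have
$(s-1)V_\ell\neq V_\ell$ if and only if $\det(T-s)\in Y$. In that case a
fraction at least $1-1/\ell$ of the vectors $v$ lies outside $(s-1)V_\ell$.
It remains to apply \eqref{polys}.
\end{proof}

Put $\eta=1/(8A+8)$ and $y=q^\eta$.

\begin{lemma}\label{sievelem}
Let $\mathcal P$ be a finite set of odd primes different from $p$. For
$\ell\in\mathcal P$ let $\Omega_\ell\subset\Gamma_\ell(q)$ be invariant, of
density $\delta_\ell\in(0,1)$. Put
$$
h(m)=\prod_{\ell\mid m}\frac{\delta_\ell}{1-\delta_\ell},
\qquad S=\sum_{m\leq y}h(m),
$$
where $m$ runs over square-free products of primes of $\mathcal P$. Then
$$
\Pr(\Fr_\ell\not\subset\Omega_\ell\text{ for all }\ell\in\mathcal P)
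\leq S^{-1}+O(q^{-1/4}).
$$
\end{lemma}

\begin{proof}
By Theorem \ref{chebthm}, the probability that $\Fr_\ell\subset\Omega_\ell$
for all $\ell\mid m$ is $\prod_{\ell\mid m}\delta_\ell+r_m$, with
$r_m\ll m^Aq^{-1/2}$. Selberg's sieve \cite[Ch.~6]{IK} bounds the probability
in the lemma by
$$
S^{-1}+\sum_{m_1,m_2\leq y}|r_{\operatorname{lcm}(m_1,m_2)}|.
$$
The sum is $O(y^{2A+2}q^{-1/2})=O(q^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Put $w=y^{1/4}$. Replacing $z$ by $\max(z,\ell_0)$ changes $\log z$ by a
bounded factor, and the assertion is trivial for $z>w$. So assume that
$\ell_0\leq z\leq w$. Let $\mathcal P$ consist of the primes $\ell\neq p$
with $z<\ell\leq w$, and apply Lemma \ref{sievelem} to $\Omega_\ell=E_\ell$.

The sum of $h(m)$ over all square-free products of primes of $\mathcal P$ is
$\prod(1-\delta_\ell)^{-1}$. Choose such an $m$ at random with probability
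proportional to $h(m)$. Then $\ell$ divides $m$ with probability
$\delta_\ell$. By Lemma \ref{denslem} and Mertens' estimates, the expectation
of $\log m$ is
$$
\sum_{\ell\in\mathcal P}\delta_\ell\log\ell\leq\log w+O(1)\leq\tfrac12\log y.
$$
Hence $m\leq y$ with probability at least $1/2$, and
$$
S\geq\frac12\prod_{\ell\in\mathcal P}(1-\delta_\ell)^{-1}
\gg\frac{\log w}{\log z}\gg\frac{\log q}{\log z}.
$$
So with probability $1-O(\log z/\log q)$ there is $\ell\in\mathcal P$ with
$\Fr_\ell\subset E_\ell$. By Theorem \ref{typthm}, the same estimate holds if
we also require $C$ to be typical. For these curves Theorem \ref{auxthm}
shows that $\ell$ divides every $n_d(C)$.
\end{proof}

%===================================================================
\section{Monodromy and Equidistribution}\label{equi}
%===================================================================
Let $\M=\M_{g,1}$ be the moduli stack of pointed curves over $\Z$. It has
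relative dimension $N=3g-2$. It is the complement of a relative normal
crossings divisor in the smooth proper stack $\overline\M$ of stable pointed
curves, which has irreducible geometric fibers and a projective coarse space
$\overline M$ (see \cite{DM,Knu}).

Let $f:\J\to\M[1/m]$ be the universal jacobian. By Poincar\'e duality,
$$
\mathcal V=R^{2g-3}f_*(\Z/m)(g-1)\cong(\Lambda^3\J[m])(-1).
$$
The closed substacks $W_1$ and $W_1^-$ of $\J$ are smooth over $\M[1/m]$, so
they have classes in $H^{2g-2}(\J,(\Z/m)(g-1))$ that commute with base change.
The difference of these classes vanishes on the geometric fibers, since $-1$
acts trivially on cohomology of even degree. Through the Leray spectral
sequence it defines a class in $H^1(\M[1/m],\mathcal V)$ (compare
\cite[\S4]{HM}). For $m=\ell$, its pull-back to the point $(C,x)\in\M(k)$ is
by definition $\nu_\ell(C,x)$. A cocycle representing the class, together
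with the action on $\J[m]$, gives a homomorphism
$$
\rho_m:\pi_1(\M[1/m])\to\Gamma_m.
$$
It sends the Frobenius class of $(C,x)$ to $\Fr_m(C,x)$.

\begin{lemma}\label{monlem}
The image of $\pi_1(\M_\C)$ under $\rho_m$ is
$\Gamma_m(1)=V_m\rtimes\Sp_{2g}(\Z/m)$.
\end{lemma}

\begin{proof}
The topological fundamental group of $\M_\C$ is the mapping class group of a
pointed surface, and it maps onto $\Sp_{2g}(\Z/m)$. So it suffices to see
that the Torelli group maps onto $V_m$. This is the standard relation between
the Ceresa cycle and Johnson's homomorphism $\tau$, which we recall.

Over a loop representing an element $\phi$ of the Torelli group, $\J$ is a
product $S^1\times J$ of topological groups over $S^1$. The curve $W_1$ sweeps
out a $3$-cycle whose projection to $H_3(J,\Z)=\Lambda^3H_1(J,\Z)$ is
$\tau(\phi)$ (see \cite[\S\S3--4]{Hai}). The curve $W_1^-$ gives
$-\tau(\phi)$. This projection is Poincar\'e dual to the K\"unneth component
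in $H^1(S^1)\otimes H^{2g-3}(J)$. Hence $\rho_m(\phi)=(\pm2\tau(\phi),1)$,
with a fixed sign. By \cite{Joh}, $\tau$ maps the Torelli group onto
$\Lambda^3H_1(J,\Z)$. Since $m$ is odd, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chebthm}]
Choose a prime $\lambda\neq p$ that divides the order of no automorphism
group of a geometric point of $\overline\M$, and identify
$\overline\Q_\lambda$ with $\C$. The direct image to the coarse space is then
exact on $\lambda$-adic sheaves and commutes with base change. This lets us
use proper base change, the trace formula and Deligne's bounds on the stacks,
rational points being counted with the weights $1/\#\Aut_k$.

An irreducible representation $\pi$ of $\Gamma_m$ gives, through $\rho_m$, a
lisse sheaf $\mathcal F_\pi$ of weight $0$ on $\M[1/m]$. It is tame along the
boundary of $\overline\M[1/m]$, because the generic points of the boundary
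have characteristic $0$. So its extension by zero has no vanishing cycles at
$p$ \cite[Exp.~XIII, 2.1.11]{SGA7}, and
$$
H^i_c(\M_\kb,\mathcal F_\pi)\cong H^i_c(\M_\C,\mathcal F_\pi).
$$
The right side is a direct summand of the corresponding group for the moduli
space with level $3$ structure. That space is a fixed complex variety, and a
triangulation shows that the dimension is $O(\dim\pi)$. By Lemma \ref{monlem},
the group $H^{2N}_c$ vanishes unless $\pi$ has nonzero coinvariants under the
normal subgroup $\Gamma_m(1)$, that is, unless $\pi$ is a character
$\chi\circ\mu$. For every other $\pi$, the trace formula and \cite{Del},
applied to the dual of $\pi$, give
$$
\sum_{(C,x)}\frac{\operatorname{tr}\pi(\Fr_m(C,x))}{\#\Aut_k(C,x)}
\ll q^{N-1/2}\dim\pi.
$$
For the trivial representation they show that the total weight is
$q^N+O(q^{N-1/2})$.

Expand the characteristic function of $E$ as
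$\sum c_\pi\operatorname{tr}\pi$. The terms $\pi=\chi\circ\mu$ add up to the
constant $\delta(E)$ on $\Gamma_m(q)$. Since $\sum|c_\pi|^2\leq1$, we have
$\sum|c_\pi|\dim\pi\leq(\#\Gamma_m)^{1/2}\leq m^A$. So the remaining terms
contribute $O(m^Aq^{-1/2})$ to the probability.
\end{proof}

%===================================================================
\section{Proof of the Auxiliary Theorem}\label{auxpf}
%===================================================================
We first recall the Abel--Jacobi map over $\kb$ (see \cite[\S1]{BST} and
\cite{Sch1}). Let $X$ be a curve or an abelian variety over $k$, let
$\ell\neq p$, and put $L=H^{2r-1}(X_\kb,\Zl(r))$. This is a free
$\Zl$-module. By the Hochschild--Serre spectral sequence, the class in
$H^{2r}(X,\Zl(r))$ of a homologically trivial cycle of codimension $r$ lies in
the subgroup $H^1(k,L)=L/(F-1)L$. The eigenvalues of $F$ on $L$ have complex
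absolute value $q^{1/2}$, so $(F-1)^{-1}$ identifies this subgroup with
$(L\otimes\Ql/\Zl)^F$. Passing to the limit over finite extensions of $k$, we
get a homomorphism
$$
a:\CH^r(X_\kb)_{\rm hom}\to L\otimes\Ql/\Zl,
$$
which commutes with Galois action and with correspondences.

For $d$-cycles on $J$ the module $L$ is
$$
L_d=(\Lambda^{2d+1}H)(-d),\qquad H=T_\ell(J).
$$
The Pontryagin product $*$ of cycles corresponds to the exterior product on
$\Lambda^\bullet H$. The common class $\theta\in(\Lambda^2H)(-1)$ of $W_1$ and
$W_1^-$ is the tensor dual to the Weil pairing. Since $W_1^{*d}=d!\,W_d$, we
have
\begin{equation}\label{pontr}
d!\,Z_d=Z_1*\sum_{i=0}^{d-1}W_1^{*i}*(W_1^-)^{*(d-1-i)}.
\end{equation}

\begin{lemma}\label{leflem}
Let $\ell\geq\ell_0$ and $1\leq d\leq g-2$. There is a $\Zl$-linear map
$r_d:L_d\to L_1$, commuting with $F$, such that $r_d(a(Z_d))=a(Z_1)$.
\end{lemma}

\begin{proof}
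As $\ell>g$, formula \eqref{pontr} gives
$(d-1)!\,a(Z_d)=\theta^{d-1}\wedge a(Z_1)$. In a symplectic basis,
multiplication by $\theta^{g-3}$ from $\Lambda^3$ to $\Lambda^{2g-3}$ is given
by an integer matrix that depends only on $g$. Its determinant is nonzero, by
the hard Lefschetz theorem for an exterior algebra. Taking $\ell_0$ greater
than the absolute value of this determinant, we get an isomorphism
$\Theta:L_1\to L_{g-2}$. Put
$r_d(u)=(d-1)!\,\Theta^{-1}(\theta^{g-2-d}\wedge u)$.
\end{proof}

\begin{lemma}\label{intlem}
If $C$ is typical and $\{a,b,c\}$ is admissible, then
$\alpha_a\alpha_b\alpha_c/q$ is not an algebraic integer.
\end{lemma}

\begin{proof}
These numbers are all conjugate over $\Q$, so one triple suffices. Choose a
$p$-adic valuation $v$ of $\overline\Q$ with $v(q)=1$. The $p$-rank is the
number of roots of $P_C$ of valuation $0$. So $v(\alpha_a)=v(\alpha_b)=0$ for
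some $a\neq b$, and then $b\neq-a$. Take $c$ with $|c|\neq|a|,|b|$. Replacing
$c$ by $-c$ if necessary, we have $v(\alpha_c)\leq1/2$. Hence
$v(\alpha_a\alpha_b\alpha_c/q)\leq-1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{auxthm}]
As in \cite{Blo,BST}, we look for a quotient of $L_1$ that receives no map
from the Tate module of a jacobian. By Hensel's lemma there is an $F$-stable
decomposition
$$
L_1=L'\oplus L'',
$$
such that $F-1$ is nilpotent on $L'/\ell L'$ and invertible on $L''$. Let
$e:L_1\to L'$ be the projection, and consider the homomorphism
$$
\varphi=e\circ r_d\circ a:\CH_d(J_\kb)_{\rm hom}\to L'\otimes\Ql/\Zl.
$$

\begin{claim}\label{cl1}
$\varphi(Z_d)\neq0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl1}]
The class of $Z_1$ in $H^1(k,L_1)$ reduces to $\nu_\ell(C,x)$ modulo $\ell$.
By (b), $a(Z_1)\neq0$. Being fixed by $F$, the element $a(Z_1)$ lies in
$L'\otimes\Ql/\Zl$. So $\varphi(Z_d)=e(a(Z_1))=a(Z_1)$.
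\end{proof}

\begin{claim}\label{cl2}
The map $\varphi$ vanishes on algebraically trivial cycles.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl2}]
The eigenvalues of $F$ on $L_1$ are the $\alpha_c$ and the numbers
$\alpha_a\alpha_b\alpha_c/q$ attached to admissible triples. By (a), the
integer $P_C(1)=\prod(1-\alpha_c)$ is prime to $\ell$, so no $\alpha_c$ is an
eigenvalue on $L'$. By Lemma \ref{intlem}, no eigenvalue of $F$ on $L'$ is an
algebraic integer. The same then holds for $F^n$, for every $n\geq1$.

Algebraically trivial cycles are generated by the cycles $\Xi_*(\xi)$, where
$\xi$ is a divisor of degree $0$ on a smooth projective connected curve $B$
over $\kb$ and $\Xi$ is a correspondence from $B$ to $J_\kb$. Both $B$ and
$\Xi$ are defined over some $\F_{q^n}$. So the map
$$
e\circ r_d\circ\Xi_*:H^1(B,\Zl(1))\to L'
$$
commutes with $F^n$. Its source is the Tate module of the jacobian of $B$,
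on which all eigenvalues of $F^n$ are algebraic integers. As $L'$ is
torsion-free, the map is zero. Therefore
$\varphi(\Xi_*\xi)=(e\circ r_d\circ\Xi_*)(a(\xi))=0$.
\end{proof}

Thus $\varphi$ is a homomorphism from the Griffiths group to an
$\ell$-primary torsion group, and it does not kill $Z_d$. Hence $\ell$ divides
$n_d(C)$.
\end{proof}

%===================================================================
\section{Typical Curves}\label{typsect}
%===================================================================
Theorem \ref{typthm}, with $\epsilon=\eta/2$, is the combination of the next
two lemmas.

\begin{lemma}
With probability $1-O(q^{-\eta/2})$, the polynomial $P_C$ has distinct roots
and $\Gal(P_C/\Q)=\B_g$.
\end{lemma}

\begin{proof}
{\em The argument is that of \cite{Cha,Kow}.} Fix $\sigma\in\B_g$ and a prime
$\ell\geq\ell_0$, $\ell\neq p$. Consider the points of
$\G_{\rm m}^g(\overline\F_\ell)$ with
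$$
t_i^\ell=t_{\sigma(i)}\quad\text{for all }i,
$$
where $t_{-i}=q/t_i$. They form a fiber of a separable isogeny of degree
$\det(\ell-\sigma)\geq(\ell-1)^g$; here $\sigma$ is viewed as a signed
permutation matrix. They map to $\A^g(\F_\ell)$, at most $\#\B_g$ to one.
Only $O(\ell^{g-1})$ elements of $\A^g(\F_\ell)$ have a repeated root. So the
set $R_\ell$ of polynomials with distinct roots that arise in this way has
$\#R_\ell\gg\ell^g$. By \eqref{polys}, the corresponding subset
$\Omega_\ell$ of $\Gamma_\ell(q)$ has density $\gg1$, and it is a proper
subset.

Apply Lemma \ref{sievelem} to the primes $\ell\neq p$ between $\ell_0$ and
$y$. The terms of $S$ with $m$ prime already give $S\gg y/\log y$. So with
probability $1-O(q^{-\eta/2})$ there is a prime $\ell$ with
$P_C\bmod\ell\in R_\ell$. Then $P_C$ has distinct roots, and a Frobenius
element at $\ell$ in $\Gal(P_C/\Q)$ is conjugate to $\sigma$ in $\B_g$. Do
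this for every $\sigma$. A subgroup of a finite group that meets all conjugacy
classes is the whole group.
\end{proof}

\begin{lemma}
The $p$-rank of $J$ is at most $1$ with probability $O(q^{-\eta})$.
\end{lemma}

\begin{proof}
\noindent{\bf Case 1: $q\geq p^2$.}
Let $\mathcal L$ be the determinant of the Hodge bundle on $\overline\M$. The
determinant of the Hasse--Witt map is a section of $\mathcal L^{p-1}$ on
$\overline\M_{\F_p}$. It does not vanish at a stable curve whose components are
all rational. So its zero locus is a divisor $\Delta$, which contains all
non-ordinary smooth curves.

Fix a projective embedding of $\overline M$ over $\Z$, and let $\mathcal H$ be
the pull-back of $\mathcal O(1)$ to $\overline\M$. We have
$$
(\Delta\cdot\mathcal H^{N-1})=(p-1)(\mathcal L\cdot\mathcal H^{N-1}),
$$
and the last intersection number does not depend on $p$, by flatness. The
automorphism groups of the points of $\overline\M$ have bounded order. Hence the
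image of $\Delta$ in projective space, which has pure dimension $N-1$, has
degree $O(p)$. It therefore has $O(pq^{N-1})$ points over $k$. The pointed
curves over $k$ lying above one such point are twists of each other, and their
weights add up to at most $1$. So $C$ is non-ordinary with probability
$O(p/q)=O(q^{-1/2})$.

\noindent{\bf Case 2: $q=p$.}
Here the previous bound is useless, and we borrow the argument used for
abelian surfaces in \cite{Ogu}. If the $p$-rank is at most $1$, then
$T^{2g-1}$ divides $P_C$ modulo $p$, so $p$ divides the coefficient $a_2$. But
$|a_2|\leq\binom{2g}{2}p$. This leaves $O(1)$ possible values of $a_2$. Choose
a prime $\ell$ with $y/2\leq\ell\leq y$. Then $P_C\bmod\ell$ lies in a fixed
union of $O(1)$ hyperplanes of $\A^g$. By \eqref{polys} and Theorem
\ref{chebthm}, this has probability $O(\ell^{-1}+\ell^Aq^{-1/2})=O(q^{-\eta})$.
\end{proof}

%===================================================================
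\section{The Prime Factors of the Order}\label{eksect}
%===================================================================
In codimension two, Theorem \ref{auxthm} has a partial converse. It rests on
the following consequence of the Merkurjev--Suslin theorem, proved in
\cite{CSS}: if $X$ is a smooth projective geometrically integral variety over
a finite field and $\ell\neq p$, then the cycle map to $H^4(X,\Zl(2))$ is
injective on the $\ell$-primary torsion of $\CH^2(X)$. In particular, $a$ is
injective on the $\ell$-primary torsion of $\CH^2(J_\kb)$.

Let $C$ be typical. Taking the product over admissible triples, put
$$
Q(T)=\prod_{\{a,b,c\}}(qT-\alpha_a\alpha_b\alpha_c)\in\Z[T].
$$
Then $Q(1)=D(P_C)$, in the notation of \eqref{defD}. Since
$|\alpha_a\alpha_b\alpha_c|=q^{3/2}$, we have
\begin{equation}\label{size}
0<|D(P_C)|\leq q^{O(1)}.
\end{equation}

\begin{lemma}\label{uplem}
If $C$ is typical and has a $k$-point, then every prime factor of
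$n_{g-2}(C)$ divides $pD(P_C)$.
\end{lemma}

\begin{proof}
Let $\ell\nmid pD(P_C)$, and put $L=H^3(J_\kb,\Zl(2))$ and $U=L\otimes\Ql$.
Let $U_0$ be the image of the cup product
$$
\NS(J)\otimes H^1(J_\kb,\Ql(1))\to U.
$$
Over $\overline\Q_\ell$, the space $H^1(J_\kb,\Ql(1))$ has a basis of
eigenvectors $u_i$ for $F$, with eigenvalues $\alpha_i$. Up to a Tate twist,
the products $u_a\wedge u_b\wedge u_c$ form a basis of $U$, with eigenvalues
$\alpha_a\alpha_b\alpha_c/q$. Those with $\{a,b,c\}$ admissible are killed by
$Q(F)$. The others have the form $u_a\wedge u_{-a}\wedge u_c$. They lie in the
span of $U_0$, because $u_a\wedge u_{-a}$ is a combination of divisor classes
by Tate's theorem \cite{Tat}. Hence $Q(F)U\subset U_0$.

The cycle $Z=Z_{g-2}$ is defined over $k$, so
$$
D(P_C)\,a(Z)=Q(F)\,a(Z)\in(U_0+L)/L.
$$
By Kummer theory, $a$ maps the $\ell$-primary torsion of $\Pic^0(J_\kb)$ onto
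$H^1(J_\kb,\Zl(1))\otimes\Ql/\Zl$. So every element of $(U_0+L)/L$ has the form
$a(Z')$, where $Z'$ is a sum of products of a divisor with a torsion element of
$\Pic^0(J_\kb)$. Such a cycle $Z'$ is torsion and algebraically trivial. Choose
it so that $a(D(P_C)Z-Z')=0$. The cycle $D(P_C)Z-Z'$ is torsion by Soul\'e's
theorem, and its order is prime to $\ell$ by the injectivity recalled above.
Since $\ell\nmid D(P_C)$, the order of $Z$ modulo algebraic equivalence is
prime to $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ekthm}]
For a typical pointed curve and a prime $\ell\geq\ell_0$, $\ell\neq p$,
Theorem \ref{auxthm} and Lemma \ref{uplem} give the implications
\begin{equation}\label{sandwich}
\Fr_\ell\subset E_\ell\ \Longrightarrow\ \ell\mid n_{g-2}(C)
\ \Longrightarrow\ \Fr_\ell\subset E'_\ell.
\end{equation}
Part (a) follows from Lemma \ref{denslem} and Theorems \ref{chebthm} and
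\ref{typthm}.

For (b) we use the method of moments, as in \cite{Bil}. Define $u$ by
$\log u=(\log q)/(\log\log q)^{1/4}$, so that $u=q^{o(1)}$. Let $\mathcal P$
be the set of primes $\ell\neq p$ with $\ell_0\leq\ell\leq u$. Let $X$ and $X'$
count the primes $\ell\in\mathcal P$ with $\Fr_\ell\subset E_\ell$ and
$\Fr_\ell\subset E'_\ell$, respectively. By \eqref{size}, the integer
$pD(P_C)$ has $O((\log\log q)^{1/4})$ prime factors outside $\mathcal P$. So
for typical curves, Lemma \ref{uplem} and \eqref{sandwich} give
$$
X\leq\omega(n_{g-2}(C))\leq X'+O\bigl((\log\log q)^{1/4}\bigr).
$$
By Lemma \ref{denslem} and Theorem \ref{chebthm}, the nonnegative variable
$X'-X$ has expectation
$$
\ll\sum_\ell\ell^{-3/2}+u^{A+1}q^{-1/2}\ll1.
$$
It is therefore enough to prove the limit law for $X$.

Let $X^*$ be a sum of independent Bernoulli variables with means
$\delta(E_\ell)$, $\ell\in\mathcal P$. Its mean and its variance are both
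$\log\log q+O(\log\log\log q)$. The summands are bounded and the variance tends
to infinity, so the moments of $(X^*-\log\log q)/\sqrt{\log\log q}$ converge to
those of the standard normal law. Now expand $X^j$ as a sum over $j$-tuples of
primes and apply Theorem \ref{chebthm} to each term. For fixed $j$, the $j$th
moments of $X$ and $X^*$ differ by
$$
O(u^{j(A+1)}q^{-1/2})=O(q^{-1/2+o(1)}).
$$
Hence the normalized moments of $X$ have the same limits, and (b) follows.
\end{proof}

%===================================================================
\section{Examples over Small Fields}\label{examples}
%===================================================================
We pass from large fields to small ones, and from small genus to large genus,
by taking covers.

\begin{lemma}\label{coverlem}
Let $C'\to C$ be a finite morphism of curves over $\kb$. A prime that divides
$n_1(C)$ and does not divide the degree of the morphism divides $n_1(C')$.
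\end{lemma}

\begin{proof}
Let $e$ be the degree, and choose compatible base points. The induced
homomorphism of jacobians commutes with $-1$ and pushes the Ceresa cycle of
$C'$ forward to $e$ times that of $C$. So $n_1(C)$ divides $e\,n_1(C')$.
\end{proof}

\begin{lemma}\label{desclem}
For every $q$ and every $z\geq2$ there is a curve $C$ over $\F_q$ such that
$n_1(C)$ has a prime factor greater than $z$.
\end{lemma}

\begin{proof}
Since $(\log n)/(\log q^n)\to0$, Theorem \ref{mainthm} provides an integer
$n>z$, a curve $C_0$ of genus $3$ over $\F_{q^n}$, and a prime $\ell>n$ that
divides $n_1(C_0)$. Let $X$ be the Weil restriction of $C_0$ to $\F_q$. Over
$\kb$ it is the product of the $n$ conjugates of $C_0$.

A curve over a finite field has a divisor of degree $1$. Take one on $C_0$,
and let $\Delta$ be the sum of the pull-backs of its conjugates to $X$. This
divisor is defined over $\F_q$, and $8\Delta$ is very ample. Embed $X$ by
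$8\Delta$. By Poonen's Bertini theorem \cite{Poo}, a smooth projective variety
over a finite field has smooth hypersurface sections of every sufficiently
large degree. So we can cut $X$ successively by $n-1$ hypersurfaces over
$\F_q$, of degrees $m_1,\dots,m_{n-1}$ prime to $\ell$, and arrive at a smooth
curve $C$. It is geometrically connected, because an ample divisor on a smooth
connected projective variety of dimension at least $2$ is connected.

The degree of the projection $C_\kb\to(C_0)_\kb$ is the intersection number of
$C$ with a fiber of $X_\kb\to(C_0)_\kb$, namely
$$
8^{n-1}m_1\cdots m_{n-1}\,(n-1)!.
$$
This is prime to $\ell$. By Lemma \ref{coverlem}, $\ell$ divides $n_1(C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smallthm}]
Call a pair $(g,q)$ {\em good} if a curve with the required property exists.
By \cite[Prop.~1.4]{EHK}, a curve of genus $h$ over a finite field has a double
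cover of genus $g$, over the same field, for every $g\geq4h$. A prime greater
than $z$ is odd. So Lemma \ref{coverlem} shows that if $(h,q)$ is good, then
$(g,q)$ is good for all $g\geq4h$.

By Theorem \ref{mainthm}, there is $q_0$ such that $(g,q)$ is good whenever
$3\leq g\leq11$ and $q\geq q_0$. Taking $h=3$, we see that $(g,q)$ is good for
all $g\geq3$ and $q\geq q_0$. For each of the finitely many $q<q_0$, Lemma
\ref{desclem} gives one good pair $(h,q)$, and then only finitely many pairs
$(g,q)$ fail to be good.
\end{proof}

\end{document}
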